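\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,framed,float}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\nul}{null}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}

\title{A Polynomial Kernel for Vertex Multiway Cut}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that \textsc{Vertex Multiway Cut}, with any number of terminals, has a deterministic polynomial kernel parameterized by the solution size. The best previous kernel had quasi-polynomial size.

The kernel follows from a covering theorem. Given an undirected graph with $k$ deletable terminals, one can find in polynomial time a set of $k^{O(1)}$ vertices that contains a minimum vertex multicut for every set of terminal pairs. Thus vertex multicut-mimicking networks have polynomial size.

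Our proof adapts the heavy-coordinate method that Clarkson, Wang and Woodruff developed for Tukey regression, with pieces of the graph in the role of coordinates. We find a small set of pieces, fixed in advance, outside of which every minimum multicut looks more like a two-way cut. The number of these pieces depends on the \emph{relative} precision required, so the argument can be repeated at finer and finer scales with polynomial total loss. The degree of the polynomial is a very large absolute constant.
\end{abstract}

\section{Introduction}

Dimension counting is behind the known polynomial kernels for many graph separation problems. One assigns a vector to each vertex, shows that the vertices needed by optimal solutions are linearly independent of the rest, and removes a vertex that is not needed. The result is an equivalent instance whose size is polynomial in the parameter. Kratsch and Wahlstr\"om~\cite{KW} introduced this approach, building on Lov\'asz~\cite{Lov}.

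\textsc{Multiway Cut} is a well-known case that it has not resolved. In the vertex version we are given an undirected graph, a set of terminals and a budget $\ell$. We must delete at most $\ell$ non-terminal vertices so that no two terminals remain connected. The edge version reduces to the vertex version, and is NP-hard for three terminals~\cite{Dahl}. Both versions are fixed-parameter tractable in $\ell$~\cite{Marx}. For $s$ terminals, \cite{KW} gives a randomized kernel with $O(\ell^{s+1})$ vertices. Whether the exponent can be made independent of $s$ has been open since that work appeared in 2012.

Wahlstr\"om~\cite{Wah} obtained a kernel of size $\ell^{O(\log^3\ell)}$ for the edge version, by combining dimension counting with a decomposition along sparse cuts. Anand, Lee, Li and Saranurak~\cite{ALLS} improved this to $\ell^{O(\log^2\ell)}$. Very recently, Eiben, Sharma and Wahlstr\"om~\cite{ESW} obtained quasi-polynomial kernels and mimicking networks for the vertex version. In this paper we give polynomial bounds for the vertex version.

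\paragraph{Notation.}
For a vertex set $X$ in a graph $G=(V,E)$, $N(X)$ is the set of vertices outside $X$ with a neighbor in $X$, and $N[X]=X\cup N(X)$. Vertex sets are \emph{separated} if they are pairwise disjoint and no edge joins two of them. Disjoint paths are vertex-disjoint, and a path may be a single vertex. For a set function $f$ we write $f(A\mid F)=f(A\cup F)-f(F)$.

\subsection{Our Setting}

We are given $G$ and a set $T$ of $k\ge2$ terminals, which we allow to be deleted. A \emph{query} consists of a set $T_0\subseteq T$ and a set of pairs of terminals. A \emph{cut} for the query is a vertex set $C\supseteq T_0$ such that no requested pair is connected in $G-C$. A \emph{minimum cut} is a smallest cut for some query. Since $T$ is always a cut, minimum cuts have at most $k$ vertices.

\subsection{Our Contributions}

\paragraph{Covering All Multicuts.}
Our main result is the following.

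\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time algorithm that, given $G$ and $T$, finds a set $Z\supseteq T$ of $k^{O(1)}$ vertices containing a minimum cut for every query. It also finds a graph on $Z$ in which every query has the same minimum cut size as in $G$.
\end{theorem}

The bound in~\cite{ESW} is quasi-polynomial. To our knowledge, the existence of such a set $Z$ of polynomial size was not known.

\paragraph{Kernels.}
Known preprocessing rules then give polynomial kernels.

\begin{theorem}\label{thm:kernel}
The following problems have deterministic polynomial kernels: \textsc{Vertex Multiway Cut} parameterized by the solution size, and \textsc{Vertex Multicut} parameterized by the solution size plus the number of requested pairs.
\end{theorem}

The exponents are enormous, and we have not tried to optimize them.

\paragraph{Relation to Earlier Techniques.}
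Clarkson, Wang and Woodruff~\cite{CWW} showed that in a low-dimensional subspace, the large coordinates of all vectors of small Tukey loss lie in one small set. They find this set in two ways: by repeatedly removing the rows of high leverage, or by hashing the rows so that the few interfering coordinates land elsewhere. Our two marking algorithms follow these two schemes.

Essential vertices, sink copies and products of gammoids come from~\cite{KW}. Using them together with a graph decomposition comes from~\cite{Wah}. Our time-ordered scores extend to general graphs an ordering argument of He, Li and Wahlstr\"om~\cite{HLW} for acyclic graphs. To avoid randomness we use the Wronskian method of~\cite{GK}, in the way it was applied to bipartite matching in~\cite{CGGRT,KS}. Koana and Kumabe~\cite{KK} have already derandomized two-way cut covering, and we claim no novelty for that step.

\section{Technical Overview}

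Call a non-terminal vertex \emph{essential} if, for some query, it lies in every minimum cut. It suffices to find one inessential vertex in every large graph. We call the components of $G-C$ the \emph{labels} of $C$. The method of~\cite{KW} spends one tensor factor of dimension $k$ on each label, so our goal is a large region in which only two labels matter.

\subsection{The Structural Theorem}

We apply dimension counting to whole pieces of a region, and ask each piece for many dimensions instead of one.

\begin{theorem}[Informal]
Suppose a region is entered through $b$ vertices and contains many separated pieces. Call a piece heavy if there are $s$ subspaces that together cover all but $\alpha$ of the other pieces, while each of them misses $m$ dimensions of this piece. Then a set of $O(\alpha(b/m)^s)$ pieces contains all the heavy ones.
\end{theorem}

The gain is that $b/m$ can be a constant even when $b$ is as large as $k$. So we can improve the precision by a constant factor while shrinking the region by only a constant factor. After $O(\log k)$ such improvements the error is less than one vertex.

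\subsection{Reducing to Two Labels}

The vertices of a minimum cut inside a region can be reached from its boundary by disjoint paths. For a two-way cut, each of the two sides can supply all of these paths by itself. We measure progress by the \emph{deficiency} of a label, which is the number of cut vertices it cannot reach in this way. In a piece that is not heavy, either the cut becomes smaller or we get closer to having two labels of small deficiency.

\subsection{Shared Boundary Vertices}

For vertex cuts the boundary need not shrink with the region, since many pieces can be adjacent to the same vertices. This could keep $b/m$ large forever. A second use of the structural theorem deals with this. For most pieces, every minimum cut either deletes almost all of the old boundary vertices, or has almost no vertices in the piece. We may therefore give each boundary vertex a weight that decays with its age.

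It remains to produce the pieces. We use an expander decomposition whose overhead depends on the number of pieces, and not on the size of the graph. Either its pieces lead to regions with small weighted boundary, or they mostly share one label. Both outcomes are progress.

\section{Preliminaries}

\subsection{Facts Regarding Submodular Functions}

A submodular function on a lattice of sets described by implications can be minimized in polynomial time, and its smallest minimizer can be found~\cite{GLS}. We also use Gomory--Hu trees.

\begin{theorem}[\cite{GH,GR}]\label{thm:gh}
Given a symmetric submodular function $f$ on $[p]$, one can find in polynomial time a tree on $[p]$ with the following property. For each tree edge $ij$, the two sides of that edge minimize $f$ among all sets that separate $i$ from $j$.
\end{theorem}

\subsection{Facts Regarding Gammoids}

A digraph with a set of sources defines a matroid on its nodes, called a \emph{gammoid}. The rank $r(A)$ is the largest number of disjoint paths from the sources to $A$. We write $\cl$ for closure, and $\nul(A)=|A|-r(A)$. A set $F$ \emph{blocks} $A$ if it meets every path from a source to $A$. In that case $A\subseteq\cl(F)$ and $r(A)\le|F|$.

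\begin{lemma}\label{lem:tensor}
Fix $s$. Given gammoids on $E_1,\dots,E_s$ with ranks $r_1,\dots,r_s$, there is a monotone submodular function $\rho$ on subsets of $\prod_hE_h$, with $\rho(\emptyset)=0$ and computable in deterministic polynomial time, such that for all $A_h,F_h\subseteq E_h$,
\[
\Big|\,\rho\Big(\prod_hA_h\ \Big|\ \{x: x_h\in F_h\text{ for some }h\}\Big)-\prod_hr_h(A_h\mid F_h)\Big|\le\frac14 .
\]
\end{lemma}

\begin{proof}
First consider one gammoid, on the nodes $[n_0]$. Form a bipartite graph with the non-sources on the left and all nodes on the right. Join each left node to its own right copy and to its in-neighbors. Let $r^*(A)$ be the size of a largest matching into a set $A$ of right nodes. The duality theorem of Ingleton and Piff~\cite{IP} states that
\[
r(A)=|A|+r^*([n_0]\setminus A)-r^*([n_0]).
\]

For each right node $v$ take an unknown rational polynomial $f_v$ in the span of $x^{v\omega},\dots,x^{v\omega+\omega-1}$. For each left node $u$ require $\sum_{v\sim u}f_v$ to vanish to order $\omega+n_0$ at $x=u$. Let $\Psi$ be the matrix of this linear system, and let $\Psi_A$ consist of the columns for $A$. By K\"onig's theorem, $\rank\Psi_A\le(\omega+n_0)r^*(A)$.

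We claim that $\Psi_A$ is injective when $A$ can be matched, so that $\rank\Psi_A\ge\omega r^*(A)$ for every $A$. Suppose a solution supported on such an $A$ has $q\ge1$ nonzero polynomials. They are linearly independent, so their Wronskian is nonzero. It is a monomial times a polynomial of degree at most $q(\omega-1)$. The support has at least $q$ left neighbors $u$. For each of them, a column operation puts $\sum_{v\sim u}f_v$ in one column, so the Wronskian vanishes to order at least $\omega$ at $u$. This gives $q\omega$ nonzero roots, a contradiction.

Assign to $v$ the span $W_v$ of its $\omega$ coordinate functionals on $\ker\Psi$. Then
\[
\dim\sum_{v\in A}W_v=\omega|A|+\rank\Psi_{[n_0]\setminus A}-\rank\Psi,
\]
which is within $n_0^2$ of $\omega r(A)$.

Now let $n_0$ bound the sizes of all $s$ gammoids, take $\omega=8sn_0^{s+1}$, and define $\rho(P)=\omega^{-s}\dim\sum_{x\in P}\bigotimes_hW_{x_h}$. The tuples in the conditioning set span the kernel of the tensor product of the quotient maps by $\sum_{v\in F_h}W_v$. So the conditional value in the lemma is a product of $s$ numbers in $[0,n_0]$, the $h$-th of which is within $2n_0^2/\omega$ of $r_h(A_h\mid F_h)$.
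\end{proof}

\subsection{Facts Regarding Minimum Cuts}

Throughout, $X\subseteq V\setminus T$ and $C$ is a minimum cut. For $B\subseteq V\setminus X$, let $\cM(X,B)$ be the gammoid on $X\cup B$ with sources $B$, and with an arc $u\to v$ for every edge $uv$ with $v\in X$. The \emph{sink copy} $v'$ of $v\in X$ is an extra node with the same in-neighbors as $v$ and no outgoing arcs. The next lemma is a local form of the exchange argument in~\cite{KW}.

\begin{lemma}\label{lem:link}
For every label $K$, there are $|C\cap X|$ disjoint paths in $\cM(X,N(X))$ from $N(X)\setminus(C\cup K)$ to $C\cap X$. If $v\in X$ is essential for the query of $C$, there are $|C\cap X|+1$ such paths to $(C\cap X)\cup\{v'\}$.
\end{lemma}

\begin{proof}
Let $F$ meet all paths from $N(X)\setminus(C\cup K)$ to $C\cap X$. We show that $C'=(C\setminus X)\cup F$ is a cut. A path in $G-C'$ between a requested pair must meet $C$, and can do so only in $X$. Its initial segment, up to the first vertex of $C$, ends with a path from $N(X)\setminus C$ to $C\cap X$ that avoids $F$. Hence its first terminal lies in $K$. By symmetry so does its last terminal, which is impossible since $C$ is a cut. Thus $|F|\ge|C\cap X|$, and Menger's theorem gives the first claim.

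If the second claim fails, some $F$ with $|F|\le|C\cap X|$ also meets all paths to $v'$. By the first claim $v'\notin F$. Then $C'$ is a minimum cut, so $v\in F$. But a path that meets $F$ only in $v$ could be redirected to $v'$. So $F\setminus\{v\}$ meets all paths to $C\cap X$, contradicting the first claim.
\end{proof}

Apart from its last vertex, each of these paths lies in a single label. We say that it \emph{uses} this label.

\begin{definition}
For a set $J$ of labels, let $V_J$ be their union. A \emph{$J$-path for $X$} starts in $N(X)\cap V_J$, continues inside $X\cap V_J$, and ends at a vertex of $C\cap X$. The \emph{deficiency} $\df_J(X)$ is $|C\cap X|$ minus the largest number of disjoint $J$-paths for $X$.
\end{definition}

In particular $\df_\emptyset(X)=|C\cap X|$. We identify a label $K$ with $\{K\}$. In $\cM(X,B)$, put
\[
I_J=(C\cap X)\cup\big(B\cap(C\cup V_J)\big).
\]
This set blocks all nodes of $C\cup V_J$, and the sink copies of the vertices of $V_J\cap X$. Take the paths of Lemma~\ref{lem:link}, discard those that start outside $B$, and add trivial paths at $I_K\cap B$. This gives
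\begin{equation}\label{eq:null}
\nul(I_\emptyset)\le\nul(I_K)\le|N(X)\setminus(B\cup C)|\qquad\text{for every label }K.
\end{equation}

\begin{lemma}\label{lem:signal}
Let $Y\subseteq X$, and let $F_{J,Y}$ be the set of nodes of $\cM(X,B)$ in $(C\cup V_J)\setminus Y$. Then $r(Y\mid F_{J,Y})\ge\df_J(Y)-\nul(I_J)$.
\end{lemma}

\begin{proof}
Let $S$ be a smallest set meeting all $J$-paths for $Y$. Then $(I_J\setminus Y)\cup S$ blocks $F_{J,Y}$. Indeed, a path to $F_{J,Y}$ that avoids $I_J\setminus Y$ ends in $V_J\setminus Y$ and has its last vertex of $C$ in $Y$. From there until it first leaves $Y$, it is a reversed $J$-path for $Y$. Hence $r(F_{J,Y})\le|I_J|-\df_J(Y)$. On the other hand $F_{J,Y}\cup Y\supseteq I_J$.
\end{proof}

\section{Finding Heavy Vertices and Pieces}

\subsection{A Peeling Algorithm for Vertices}

We begin with the marking step that ends our algorithm.

\begin{lemma}\label{lem:peel}
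Given $U\subseteq X$ and an integer $\alpha\ge0$, one can mark in polynomial time at most $3\alpha|N(X)|^3$ vertices of $U$, so that the following holds. Suppose $v\in U$ is essential for a query with minimum cut $C$, and either
(i) one label contains all but at most $\alpha$ vertices of $U$, or
(ii) $\alpha\ge k$ and two distinct labels have deficiency $0$ in $X$.
Then $v$ is marked.
\end{lemma}

\begin{proof}
Let $b=|N(X)|$. If $b=0$, no minimum cut meets $X$, so assume $b\ge1$. Apply Lemma~\ref{lem:tensor} to three copies of $\cM(X,N(X))$ with all sink copies added, and represent $u\in U$ by $(u',u',u')$. In each of $\alpha$ rounds, scan the unmarked vertices. Mark a vertex if its marginal value under $\rho$, relative to the vertices marked so far in this round, is at least $1/2$. A round marks at most $2(b^3+1/4)\le3b^3$ vertices.

By Lemma~\ref{lem:link}, $v'\notin\cl(I_K)$ for every label $K$. In case (i), use this closure for the large label in all three factors. In case (ii), let the two labels be $K_1,K_2$, let $J$ consist of all other labels, and use the closures of $I_{K_1},I_{K_2},I_J$. We have $v'\notin\cl(I_J)$, since $K_1$-paths reach all of $C\cap X$ and a $K_2$-path can be redirected to $v'$.

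In both cases the three closures avoid $v'$, and they contain $u'$ for all but at most $\alpha$ vertices $u\in U$. One of the exceptions is $v$. If $v$ were never marked, some round would mark none of the exceptions. In that round $v$ has marginal value at least $3/4$, by Lemma~\ref{lem:tensor} and submodularity. This is a contradiction.
\end{proof}

\subsection{A Hashing Algorithm for Pieces}

Fix $s$, and gammoids on $E_1,\dots,E_s$ with at most $b$ sources each. We are given a list of items, where item $i$ consists of sets $A_{i,h}\subseteq E_h$ for $h\in[s]$.

\begin{definition}\label{def:heavy}
Let $m>0$ and $\alpha\ge1$. Item $i$ is \emph{$(m,\alpha)$-heavy} if there are sets $F_h\subseteq E_h$ and $S\subseteq F_1\cap A_{i,1}$ such that:
\begin{enumerate}
\item $|S|-\nul(F_1)\ge m$, and $r_h(A_{i,h}\mid F_h)\ge m$ for all $h\ge2$;
\item each item $j\ne i$ has $A_{j,1}\cap S=\emptyset$, and has a factor $h$ and a \emph{noise set} $R_j\subseteq E_h$ such that $F_h\cup R_j$ blocks $A_{j,h}$;
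\item $\sum_{j\ne i}\min\{1,|R_j|/m\}\le\alpha$.
\end{enumerate}
\end{definition}

The first factor is special, because $S$ lies inside the blocking set $F_1$. We will exploit the fact that paths reach $S$ before they reach anything that $S$ blocks.

\begin{theorem}\label{thm:struct}
One can mark in polynomial time $O_s(\alpha(b/m)^s)$ items that include all the $(m,\alpha)$-heavy items.
\end{theorem}

\begin{proof}
Assume $b\ge1$, since otherwise no item is heavy. Let $n_0=|E_1|$ and $\tau=4n_0$. We unroll the first gammoid in time. The nodes are $E_1\times[\tau]$, all copies of sources are sources, and an arc $u\to v$ becomes the arcs $(u,a)\to(v,a+1)$. Write $\hat r$ for the new rank function. Taking all time shifts of a family of disjoint paths gives
\begin{equation}\label{eq:shift}
\hat r(F\times[\tau])\ge\tau\, r_1(F)-n_0 .
\end{equation}
Apply Lemma~\ref{lem:tensor} with the unrolled gammoid as the first factor, and define the boxes $P_{i,a}=(A_{i,1}\times\{a\})\times\prod_{h\ge2}A_{i,h}$.

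Hash the items into $\lceil4\alpha\rceil$ buckets using a universal family of polynomial size. Within a bucket, order the boxes by time, breaking ties by item. The \emph{score} of item $i$ is $\sum_a\rho(P_{i,a}\mid\text{earlier boxes in its bucket})$. The scores in a bucket sum to at most $2\tau b^s$. We mark the items whose score, averaged over the hash family, is at least $\tau(m/2)^s/4$. The bound on the number of marks follows.

Let $i$ be heavy. By Markov's inequality, with probability at least $1/2$ the noise sets of the other items in its bucket have total size at most $m/2$. We show that the score of $i$ is then at least $\tau g^s/2$, where $g=\max\{1,m/2\}$. This completes the proof.

Let $R^h$ be the union of these noise sets in factor $h$. The integers $|S|-\nul(F_1)-|R^1|$ and $r_h(A_{i,h}\mid F_h\cup R^h)$, for $h\ge2$, are all at least $g$. Replace $A_{i,1}$ by $S$. This does not increase the total score of the bucket, and does not decrease the score of any other item. So it does not increase the score of $i$. Put
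\[
\hat F_a=\big((F_1\times[a])\setminus(S\times\{a\})\big)\cup(R^1\times[\tau]).
\]

Consider a box that precedes $P_{i,a}$. If it belongs to $i$, its first side lies in $\hat F_a$. If it belongs to an item with factor $h\ge2$, its $h$-th side is blocked by $F_h\cup R^h$. If it belongs to an item $j$ with factor $1$, its first side is blocked by $\hat F_a$. To see this, note that a path to it meets a copy of $F_1\cup R_j$ by time $a$. This copy is not in $S\times\{a\}$, since it would then be the last node of the path, and $A_{j,1}\cap S=\emptyset$. By Lemma~\ref{lem:tensor}, the marginal value of $P_{i,a}$ is therefore at least $\hat r(S\times\{a\}\mid\hat F_a)\,g^{s-1}-1/4$.

Finally, add the nodes of $F_1\times[\tau]$ to $R^1\times[\tau]$ in order of time, with $S$ last at each time. Each copy of a node of $F_1\setminus S$ raises the rank by at most one. So \eqref{eq:shift} gives
\[
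\sum_a\hat r(S\times\{a\}\mid\hat F_a)\ge\tau\big(r_1(F_1)-|R^1|-|F_1\setminus S|\big)-n_0\ge\tau g-\tau/4 .
\]
The score is at least $(\tau g-\tau/4)g^{s-1}-\tau/4\ge\tau g^s/2$.
\end{proof}

\subsection{Cuts in Unmarked Pieces}

Fix $X$, a set $B\subseteq V\setminus X$, and separated sets $Y_1,\dots,Y_p\subseteq X$, which we call pieces. A minimum cut $C$ is \emph{$(m,\alpha)$-tame} if $|N(X)\setminus(B\cup C)|\le m$ and there are labels $K_1,\dots,K_p$ for which the sets
\[
R_j=\big(N(Y_j)\cap(X\cup B)\big)\setminus(C\cup K_j)
\]
satisfy $\sum_j\min\{1,|R_j|/m\}\le\alpha$. From now on $s=1000$.

\begin{lemma}\label{lem:local}
One can mark in polynomial time $O(\alpha(|B|/m)^s)$ pieces so that the following holds for every unmarked piece $Y$, every $(m,\alpha)$-tame $C$, and every $t\ge200m$.
\begin{enumerate}
\item[(a)] If $C$ is tame with all $K_j$ equal, then $|C\cap Y|\le2m$.
\item[(b)] If $|C\cap X|\le t$, then two disjoint, possibly empty, label sets have deficiency at most $t/40$ in $Y$.
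\item[(c)] Suppose $|C\cap X|\le2t$ and two disjoint label sets have deficiency at most $t/20$ in $X$. Then $|C\cap Y|\le t/2$, or two distinct labels have deficiency at most $2m$ in $Y$.
\item[(d)] Suppose two distinct labels have deficiency at most $d$ in $X$. Then $|C\cap Y|\le2d+2m$, or two distinct labels have deficiency at most $2m$ in $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:struct} to $s$ copies of $\cM(X,B)$, with $A_{j,1}=Y_j$ and $A_{j,h}=N[Y_j]\cap(X\cup B)$ for $h\ge2$. We show that a piece $Y$ violating one of the statements is heavy. Write $A=N[Y]\cap(X\cup B)$.

In each case we partition the labels into classes $J_1,\dots,J_s$, some of which may be empty. We take $S=C\cap Y$ and $F_1=I_{J_1}$. For $h\ge2$ we take $F_h$ to be $I_{J_h}$ or $F_{J_h,Y}$. Another piece $Y_j$ gets the factor $h$ with $K_j\in J_h$, and the noise set $R_j$. Every path from $B$ to $N[Y_j]$ meets $N(Y_j)$, which is disjoint from $Y$. So Conditions 2 and 3 of Definition~\ref{def:heavy} hold, and only Condition 1 remains to be checked.

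\medskip\noindent\emph{Part (a).}
Only the common label $K$ needs a class. Take $J_1=\{K\}$ and $F_h=F_{\emptyset,Y}$ for $h\ge2$. If $|C\cap Y|>2m$, Condition 1 follows from \eqref{eq:null} and Lemma~\ref{lem:signal}.

\medskip\noindent\emph{Part (b).}
Take paths to $C\cap X$ as in Lemma~\ref{lem:link}. The \emph{load} of a class is the number of these paths that use its labels. Whenever the total load is at most $4t$, greedy packing gives at most $801$ classes, each of which is a singleton or has load at most $t/100$. Here every class has $\nul(I_J)\le m+t/100$. For singletons this is \eqref{eq:null}. For the other classes, discard the paths that use $J$ or start outside $B$.

If (b) fails, then $|C\cap Y|>t/40$, and at most one class has deficiency at most $t/40$ in $Y$. Let $J_1$ be this class if it exists, and let $J_1$ be empty otherwise. Use $F_{J_h,Y}$ for the rest. Condition 1 follows from Lemma~\ref{lem:signal}, since $t/40-t/100-m\ge m$.

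\medskip\noindent\emph{Parts (c) and (d).}
Let $J,J'$ be the two given label sets, and let $f$ be the given bound on their deficiencies. Fix largest families of disjoint $J$-paths and of disjoint $J'$-paths for $X$, and count both families in the load. Partition the labels into singletons and classes of load at most $\lambda$. In (c) we can take $\lambda=t/100$, as above. In (d) we take $\lambda=0$, with three classes.

Suppose $|C\cap Y|>2f+\lambda+2m$, and at most one label has deficiency at most $2m$ in $Y$. Move this label to its own class $J_1$ if it exists, and let $J_1$ be empty otherwise. For $J_1$, Condition 1 follows from \eqref{eq:null}. For the other singletons it follows from Lemma~\ref{lem:signal}.

For a class $J_h$ of load at most $\lambda$ we use $F_h=I_{J_h}$. Discard the paths that use $J_h$ or start outside $B$. There are at most $\lambda+m$ of these. Now take the remaining $J$-paths, the remaining $J'$-paths that end in $Y$ with their last vertices removed, and the trivial paths at $I_{J_h}\cap B$. These paths are disjoint and end in $I_{J_h}\cup A$. Therefore
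\[
r(A\mid I_{J_h})\ge|C\cap Y|-2f-\lambda-m\ge m .
\]
This proves (d). It also proves (c), where $2f+\lambda+2m\le t/2$.
\end{proof}

The next lemma will let us discount old boundary vertices.

\begin{lemma}\label{lem:hub}
One can mark in polynomial time $O(\alpha(|B|/m)^3)$ pieces so that every unmarked piece $Y$ and every $(m,\alpha)$-tame $C$ satisfy
\[
\min\big\{|C\cap Y|,\ |(N(Y)\cap B)\setminus C|\big\}\le2m .
\]
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:struct} with three factors. The first is $\cM(X,B)$, with $A_{j,1}=Y_j$. The other two have node set $B$, all sources, with $A_{j,2}=A_{j,3}=N(Y_j)\cap B$.

Suppose both quantities exceed $2m$. List the labels in any order, and split the list at a weighted median. This gives classes $J_2$, $J_1=\{K\}$ and $J_3$, where each of $V_{J_2},V_{J_3}$ contains at most half of $(N(Y)\cap B)\setminus C$. Take $S=C\cap Y$, $F_1=I_K$, and $F_h=B\cap(C\cup V_{J_h})$ for $h=2,3$. Assign the other pieces to factors by their labels as before, with noise $R_j\cap B$ in factors $2$ and $3$. Then $Y$ is heavy.
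\end{proof}

\section{The Decomposition}

A set $Y$ with a probability measure $\mu$ has \emph{expansion $\psi$} if, for every vertex set $C$, the largest measure of a component of $G[Y]-C$ is at least $1-|C\cap Y|/\psi$. Our measures are always uniform on $U\cap Y$, for a set $U$ that is clear from context. The \emph{plurality label} of $Y$ is a label containing the most vertices of $U\cap Y$. In this section $0<\gamma<1/2$ and $0<\delta\le\gamma/10$ are constants.

\subsection{Finding a Separator}

The following lemma is a variant of the region-growing arguments of~\cite{LR,Sey}.

\begin{lemma}\label{lem:oracle}
Let $\mu$ be uniform on $U\subseteq Y$, with $|U|\ge2$, and let $\psi>0$. In polynomial time one can either certify that $Y$ has expansion $\Omega(\psi)$, or find $F\subseteq Y$, a nonempty $W\subseteq U$, and $2\le\kappa\le|U|$ such that $|F|\le\psi\kappa^\delta\mu(W)$ and every component of $G[Y]-F$ meeting $W$ has measure at most $1/\kappa$.
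\end{lemma}

\begin{proof}
If $U$ meets two components of $G[Y]$, we can take $F=\emptyset$ and $\kappa=2$. So assume $G[Y]$ is connected. Give each vertex a length $x_v\ge0$ and each edge $uv$ the length $(x_u+x_v)/2$. Solve the linear program that minimizes $z=\sum_vx_v$ subject to $\mathbb E_{u,v\sim\mu}\dist(u,v)\ge1$.

If the largest component left by $C\subseteq Y$ has measure $1-y<1$, then giving length $4/y$ to the vertices of $C$ is feasible. So $Y$ has expansion $z/4$. Let $\Lambda=20^{1/\delta}$. We are done unless $z\le\psi/(80(\Lambda+1))$, which we now assume.

Write $D(u,r)$ for the closed ball, and let $F(u,r)=\{v:|\dist(u,v)-r|\le x_v/2\}$. This set contains an endpoint of every edge leaving $D(u,r)$, and $\int_0^\infty|F(u,r)|\,dr\le z$.

\medskip\noindent\emph{Case 1: $\mu(D(u,1/4))\ge1/2$ for some $u\in U$.}
The triangle inequality gives $\mathbb E_v\dist(u,v)\ge1/2$. Hence $\int_{1/4}^\infty\mu(Y\setminus D(u,r))\,dr\ge1/4$. So for some $r\ge1/4$, the set $W=U\setminus D(u,r)$ is nonempty and $|F(u,r)|\le4z\mu(W)$. Take $\kappa=2$.

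\medskip\noindent\emph{Case 2: there is no such $u$.}
Let $r_j=10^{-j}/4$ and $\nu_j=\Lambda^{-j}/2$. Each $u\in U$ has a least $j\ge1$ with $\mu(D(u,r_j))\ge\nu_j$. Choose $j$ such that the set $W$ of vertices with this index has $\mu(W)\ge2^{-j}$. As centers, take a maximal subset of $W$ with pairwise distances greater than $2r_j$.

A vertex is within distance $4r_j$ of at most $\Lambda$ centers. This is because their balls of radius $r_j$ are disjoint, have measure at least $\nu_j$, and lie within distance $9r_j\le r_{j-1}$ of any one of these centers.

Let $F_0=\{v:x_v>r_j\}$. For each center $u$, choose $r\in[2r_j,3r_j]$ minimizing $|F(u,r)\setminus F_0|$. This size is at most $\sum_{v\in D(u,4r_j)}x_v/r_j$. Let $F$ be the union of $F_0$ and the chosen sets. A component of $G[Y]-F$ that meets $W$ lies in one of the chosen balls, so its measure is less than $\nu_{j-1}$. Put $\kappa=1/\nu_{j-1}$, which is at most $|U|$. Then
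\[
|F|\le(\Lambda+1)z/r_j\le\psi\,10^j/20\le\psi\kappa^\delta2^{-j}.\qedhere
\]
\end{proof}

\subsection{Decomposing into Expanding Pieces}

\begin{lemma}\label{lem:decomp}
Let $U\subseteq X$, where $|U|$ exceeds a large constant, and let $0<\phi\le|U|^{\gamma/2}$. In polynomial time one can find $q\ge1$ and $\Omega(q^{1-2\delta})$ separated pieces $Y\subseteq X$, each satisfying
\[
\frac{|U|}{2q}<|U\cap Y|\le\frac{|U|}q,\qquad |N(Y)\cap X|=O(\phi q^{3\delta}),
\]
and each having expansion $\Omega(\phi q^{-\gamma})$. Moreover, for any $1\le p\le q$ one can find $H\subseteq X$, disjoint from the pieces and of size $O(\phi q^{3\delta})$, such that $\Omega(q^{1-2\delta}/p)$ of the pieces have $|(N(Y)\cap X)\setminus H|=O(\phi q^{3\delta}p^{-\gamma})$.
\end{lemma}

\begin{proof}
Let $\mu$ be uniform on $U$. A set has \emph{level} $i$ if its measure is in $(2^{-i-1},2^{-i}]$. Start from $X$. To a set of level $i$ apply Lemma~\ref{lem:oracle} with $\psi=\phi2^{-\gamma i}$. If it returns $F$, delete $F$ and continue with the components that meet $U$. A set is \emph{final} if it is certified or has only one vertex of $U$. In the second case its expansion is $1\ge\phi|U|^{-\gamma}$.

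For $u\in U$, let $Y_u$ be the final set containing $u$, or $\{u\}$ if $u$ was deleted. Put $\xi(u)=\mu(Y_u)^{-\delta}$ and $\Xi=\int\xi\,d\mu\ge1$.

In the recursion, the sets of level $i$ form chains. Their top sets are disjoint, so there are at most $2^{i+1}$ such chains. For a chain $\cC$, let $Y_\cC$ be its top set and let $F_\cC$ be the union of its separators. A vertex $u$ belongs to $W$ at most once in a chain, and at that time $\kappa^\delta\le\xi(u)$. Hence
\begin{equation}\label{eq:chain}
|F_\cC|\le\phi\,2^{-\gamma i}\,2^{i+1}\int_{Y_\cC}\xi\,d\mu .
\end{equation}

Let $y_l$ be the measure of the vertices $u$ for which $Y_u$ has level $l$. Choose $l$ maximizing $y_l4^{\delta l}$, and put $q=2^l$. Summing a geometric series gives $\Xi=O(y_lq^{2\delta})$, so $y_l=\Omega(q^{-2\delta})$. For such a vertex $u$, let $\Sigma(u)=\sum2^{\gamma i}|F_\cC|$, where the sum is over the chains with $u\in Y_\cC$, and $i\le l$ is the level of $\cC$. By \eqref{eq:chain}, the average of $\Sigma(u)$ over these vertices is at most $2(l+1)\phi\,\Xi/y_l=O(\phi q^{3\delta})$. So half of them have $\Sigma(u)=O(\phi q^{3\delta})$.

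Also by \eqref{eq:chain}, the number of deleted vertices is $O(\phi|U|^{1-\gamma}\Xi)$, which is at most $y_l|U|/4$. We output the final sets of level $l$ with $\Sigma=O(\phi q^{3\delta})$. Their total measure is at least $y_l/4$. The neighbors in $X$ of such a piece lie in the sets $F_\cC$ above it. This proves the first statement.

For the second, group the pieces by the last chain above them of level at most $\log_2p$. There are at most $4p$ groups. Take a largest group, and let $H$ be the union of the sets $F_\cC$ for that chain and the chains above it. Both size bounds follow from the bound on $\Sigma$.
\end{proof}

\subsection{Grouping the Pieces}

\begin{lemma}\label{lem:group}
Let $Y_1,\dots,Y_p\subseteq X$ be disjoint sets of expansion $100t$, with measures $\mu_1,\dots,\mu_p$. In polynomial time one can find one of the following:
\begin{enumerate}
\item[(i)] at least $\sqrt p$ of these sets that have a common plurality label whenever $|C\cap X|\le2t$;
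\item[(ii)] at least $\sqrt p/2$ indices $i$, and separated sets $Z_i\subseteq X$, with $|N(Z_i)\cap X|\le8t$ and $\mu_i(Z_i)\ge3/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the lattice of maps $x:X\to\{-1,0,1\}$ in which no edge joins the values $-1$ and $1$. For $S\subseteq[p]$ define
\[
c(S,x)=|x^{-1}(0)|+100t\Big(\sum_{i\in S}\mu_i(x\ne1)+\sum_{i\notin S}\mu_i(x\ne-1)\Big).
\]
This function is jointly submodular, and $c(S,x)=c([p]\setminus S,-x)$. So $f(S)=\min_xc(S,x)$ is symmetric, submodular and computable in polynomial time. Take the tree of Theorem~\ref{thm:gh}, remove the edges of value at most $4t$, and call the components \emph{blocks}. A set with $f(S)\le4t$ splits no block.

Suppose $|C\cap X|\le2t$, and fix a label $K$. Let $S$ index the sets with plurality label $K$. Let $x$ be $1$ on $K$, $0$ on $C$, and $-1$ elsewhere. By expansion, $c(S,x)\le2t+\sum_i|C\cap Y_i|\le4t$. So a block of size at least $\sqrt p$ gives (i).

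Otherwise there are at least $\sqrt p$ blocks. At least half of them meet at most two removed edges, and so have $f(S)\le8t$. For each such block $S$, let $x_S$ be the smallest minimizer of $c(S,\cdot)$, choose $i\in S$, and put $Z_i=x_S^{-1}(1)$. The two bounds in (ii) follow from $c(S,x_S)\le8t$.

For distinct blocks $S,S'$, the map $-x_{S'}$ is a minimizer for $[p]\setminus S'\supseteq S$. By submodularity, $\min(x_S,-x_{S'})$ is then a minimizer for $S$, so $x_S\le-x_{S'}$. Hence the sets $Z_i$ are separated.
\end{proof}

\section{An Algorithm for Finding an Inessential Vertex}

Let $n=|V\setminus T|$. We assume that $n$ exceeds a sufficiently large constant power of $k$. The algorithm builds a tree of nested regions, and then selects a path in it. We fix the constants
\[
\sigma=10^{-2},\quad\eps=10^{-5},\quad\eta=\eps^2/40,\quad\zeta=\eps/20,\quad\gamma=\zeta\sigma/4,\quad\delta=\gamma\zeta/10,
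\]
and then a sufficiently large constant $L_0$. The quantities $L,M,q,Q$ of a step all tend to infinity with $L_0$, so their positive powers absorb constant factors. The weights below are rational. Other fractional powers may be rounded to nearby rationals, as the estimates leave room for this.

\subsection{One Recursive Step}

A \emph{node} consists of sets $\emptyset\ne U\subseteq X\subseteq V\setminus T$, weights $w:V\to(0,1]$ that equal $1$ on $X$, a bound $\beta\ge w(N(X))$, and a precision $t>0$. We refer to a node by its region $X$, and put $L=\max\{L_0,\beta/t\}$. The root has $U=X=V\setminus T$, $w\equiv1$ and $\beta=t=k$. A node with $t<1/2$ is a leaf. Every other node is processed as in Figure~\ref{fig:step}.

\begin{figure}[H]
\begin{framed}
\begin{enumerate}
\item \textbf{Decompose.} Let $M=L^{2/\eps}$, and apply Lemma~\ref{lem:decomp} with $\phi=tM$. If $q\le M$, pick one piece. It has expansion $tM^{0.9}$. If this is at least $8k^4$, \emph{halt} the whole construction. Otherwise square $M$, and start a new round inside this piece, with $U$ restricted to it. Continue until $q>M$.
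\item \textbf{Choose candidates.} Use the first case that applies. Unless it is specified, $H=\emptyset$.
\begin{enumerate}
\item[A.] \emph{$q^\gamma>M^2$, or this is the first round and $q^\gamma\ge M^{1-\zeta}$.} Take the pieces and the set $H$ from the second statement of Lemma~\ref{lem:decomp}, with $p=q^{1-\zeta}$. Add to $H$ the neighbors in $X$ of the set decomposed in the last round. Let $\beta'=\phi q^{-\gamma(1-2\zeta)}$. If $q^\gamma>M^2$, let $t'=3\beta'$ and call the step a \emph{collapse}. Otherwise let $t'=t/2$.
\item[B.] \emph{This is not the first round.} Take all the pieces. Let $\beta'=\phi q^{4\delta}$ and $t'=tM^{-\eta}$.
\item[C.] \emph{Lemma~\ref{lem:group}, applied to the pieces, returns (i).} Take those pieces, with $\beta'$ and $t'$ as in Case B.
\item[D.] \emph{It returns (ii).} Take the sets $Z_i$. Let $\beta'=9t$ and $t'=t/2$.
\end{enumerate}
\item \textbf{Reweight.} Keep $2Q$ candidates, where $Q$ is the largest possible power of $2^{100}$. Let $w'=Q^{-\sigma}w$ on $(V\setminus X)\cup H$, and $w'=1$ elsewhere.
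\item \textbf{Trim.} For the candidate coming from the piece $Y_i$, with measure $\mu_i$, find a subset $X_i$ of the candidate that minimizes $w'(N(X_i))-4\beta'\mu_i(X_i)$. Let $U_i=U\cap Y_i\cap X_i$.
\item \textbf{Mark.} Apply Lemma~\ref{lem:local} to $X$ and the sets $X_i$, with
\[
B=\{v\in N(X):w(v)>M^{-\eps}\},\qquad m=\beta M^{-\eps},\qquad\alpha=QM^{-1/4}.
\]
Keep $Q$ unmarked sets. The children are the nodes $(X_i,U_i,w',\beta',t')$.
\end{enumerate}
\end{framed}
\caption{Constructing the children of a node.}\label{fig:step}
\end{figure}

In Cases C and D the pieces have expansion $\Omega(tM^\zeta)\ge100t$, so Lemma~\ref{lem:group} applies. Step 4 is a submodular minimization. In Step 5 we have $|B|/m\le M^{2\eps}$, so the number of marks is $O(QM^{-1/4+2\eps s})\le Q$. The size condition of Lemma~\ref{lem:decomp} is checked in Lemma~\ref{lem:size}.

\begin{lemma}\label{lem:step}
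The sets $X_i$ are separated and avoid $H$, and $M^{1/3}\le Q\le q$. We have $|U_i|\ge|U|/q^3$, $w'(N(X_i))\le\beta'$ and $\beta'\ge(\beta+|H|)Q^{-\sigma}$. For every minimum cut $C$, if $K_i$ is the plurality label of $Y_i$, then
\begin{equation}\label{eq:noise}
\sum_{i=1}^{2Q}w'\big(N(X_i)\setminus(C\cup K_i)\big)\le Q^{1/10}\,|C\cap X| .
\end{equation}
\end{lemma}

\begin{proof}
The parameters of the earlier rounds are $M^{1/2},M^{1/4},\dots$. Together these rounds create at most $\phi$ boundary vertices, and shrink $U$ by a factor of at most $M^{3/2}$. Also $\beta\le tL\le\phi$.

The $w'$-weight of the boundary of a candidate is at most $(\beta+|H|)Q^{-\sigma}$ plus its number of neighbors in $X\setminus H$. We check that this sum is at most $\beta'$.
\begin{itemize}
\item In Case A, $Q\ge q^{\zeta/2}\ge M$, so $Q^{-\sigma}\le q^{-2\gamma}$. The sum is $O(\phi q^{3\delta-\gamma(1-\zeta)})\le\beta'$.
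\item In Cases B and C, $Q\ge q^{1/3}$, and the sum is $O(\phi q^{3\delta})\le\beta'$.
\item In Case D, $Q\ge q^{1/3}$, so $Q^\sigma\ge L$. The sum is at most $t+8t$.
\end{itemize}
Comparing $X_i$ with the whole candidate now gives $w'(N(X_i))\le\beta'$ and $\mu_i(X_i)\ge3/4-1/4$. Hence $|U_i|\ge|U|/(4qM^{3/2})\ge|U|/q^3$.

Next compare $X_i$ with $X_i\cap K_i$, whose neighbors lie in $C\cap X_i$ or in $N(X_i)\cap(C\cup K_i)$. This gives
\[
w'\big(N(X_i)\setminus(C\cup K_i)\big)\le|C\cap X_i|+4\beta'\mu_i(X_i\setminus K_i)\le|C\cap X_i|+O(\beta'q^\gamma/\phi)\,|C\cap Y_i| .
\]
The ratio $\beta'q^\gamma/\phi$ is $q^{2\gamma\zeta}$ in Case A, and at most $q^{\gamma+4\delta}$ in the other cases. Both are at most $Q^{1/20}$. Summing over $i$ proves \eqref{eq:noise}.
\end{proof}

Our second lemma shows that the total loss in size is polynomial.

\begin{lemma}\label{lem:size}
Consider any node other than a leaf created by a collapse. The product of the values $q$ on the path to this node is $k^{O(1)}$, its bound $\beta$ is $k^{O(1)}$, and $|U|\ge n/k^{O(1)}$. In every round, $\phi\le k^{O(1)}$ and the current set $U$ has size at least $n/k^{O(1)}$.
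\end{lemma}

\begin{proof}
Let $\Pi=t^{4/\eta}L$. We show that every step has $\Pi'\le\Pi q^{-c}$, for a constant $c>0$.

In a collapse, $t'\le tq^{-\gamma/4}$ and $L'=L_0$. In all other steps $q\le M^{2/\gamma}$. In Cases B and C we have $\beta'\le tM^2$ and $L'\le M^3$, so $\Pi'\le\Pi/M$.

The remaining steps end in the first round, so $q\le L^{O(1)}$, and they have $t'=t/2$. In Case A, $\beta'\le tM^{3\zeta}=tL^{0.3}$. In Case D, $\beta'=9t$. So $L'\le\max\{L_0,\sqrt L\}$. If $L\ge L_0^2$, then $\Pi'\le\Pi/\sqrt L$. Otherwise $q$ is bounded and $\Pi'\le\Pi/2$.

The root has $\Pi=k^{O(1)}$, and every non-leaf has $\Pi=\Omega(L)$. So at a non-leaf, both $L$ and the product of the earlier values $q$ are $k^{O(1)}$. Since $t\le k$, the same holds for $\beta$. The halting rule then gives $M\le k^{O(1)}$ in every round. A final step that is not a collapse has $q\le M^{2/\gamma}$ and $\beta'\le tM^2$. The bounds on $|U|$ follow from Lemma~\ref{lem:step}.
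\end{proof}

The exponents in this lemma do not depend on $n$. So, by induction along each path, the size condition of Lemma~\ref{lem:decomp} holds at every call. Siblings are disjoint and nonempty, so the tree has at most $2n$ nodes.

\subsection{The Recursive Algorithm}

Suppose the construction does not halt. For a node $Y$ below a node $X$, the \emph{lag} $\Delta(X,Y)$ is the product of the values $Q$ over the steps from $X$ to $Y$. We set $\Delta(X,X)=1$. For a given $\Delta$, the descendants of $X$ at lag exactly $\Delta$ are separated, and there are at most $\Delta$ of them.

For each non-leaf $X$ and each lag $\Delta>1$ that occurs, we apply Lemma~\ref{lem:hub} to these descendants inside the region $X\setminus H$. With $H,w,\beta$ those of $X$, we use
\begin{equation}\label{eq:hubparams}
\theta_0=\Delta^{-2\sigma}/3,\qquad B=H\cup\{v\in N(X):w(v)>\theta_0\},\qquad m=(\beta+|H|)\theta_0,\qquad\alpha=\Delta^{1/5}.
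\end{equation}
We say that the marked descendants are \emph{flagged by $X$}. Since $|B|/m\le\theta_0^{-2}$, there are $O(\Delta^{1/5+12\sigma})\le\sqrt\Delta$ of them. The next proof is the weighting argument of Miller~\cite{Mil} for avoiding forbidden words.

\begin{lemma}\label{lem:path}
Some path from the root to a leaf contains no flagged node.
\end{lemma}

\begin{proof}
Let $\Phi(X)$ be the sum of $\Delta(X,Y)^{-3/4}$ over all pairs $(X_0,Y)$, where $X_0$ is strictly above $X$, the node $Y$ is $X$ or lies below it, and $X_0$ flags $Y$. If $\Phi(X)<1$, then $X$ is not flagged. The root has $\Phi=0$. If $X$ is a non-leaf with $\Phi(X)<1$, then the sum of $\Phi$ over its $Q$ children is at most
\[
Q^{3/4}\Big(\Phi(X)+\sum_\Delta\Delta^{1/2-3/4}\Big)\le2Q^{3/4}<Q,
\]
where $\Delta$ ranges over the positive powers of $2^{100}$. So some child has $\Phi<1$.
\end{proof}

Fix such a path. Along it, boundary vertices of small weight can be ignored.

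\begin{lemma}\label{lem:old}
For every node $Y$ on the path, every minimum cut $C$ and every $0<\theta<1$,
\begin{equation}\label{eq:old}
\min\big\{|C\cap Y|,\ |\{v\in N(Y)\setminus C:w_Y(v)\le\theta\}|\big\}\le\beta_Y\theta .
\end{equation}
In particular, $|C\cap Y|\le3\beta_Y$.
\end{lemma}

\begin{proof}
The last claim follows from the case $\theta=1/2$. Indeed, at most $2\beta_Y$ vertices of $N(Y)$ have weight above $1/2$, and $|C\cap Y|\le|N(Y)\setminus C|$ by Lemma~\ref{lem:link}.

We prove \eqref{eq:old} by induction along the path. Let $X$ be the lowest ancestor whose lag $\Delta=\Delta(X,Y)$ satisfies $\Delta^{-\sigma}\le\theta$. If there is none, all weights at $Y$ exceed $\theta$ and we are done. Use the notation of \eqref{eq:hubparams}. By the choice of $X$, every vertex of $N(Y)$ with $w_Y(v)\le\theta$ lies in $N(X)\cup H$. By Lemma~\ref{lem:step}, $\beta_Y\ge(\beta+|H|)\Delta^{-\sigma}$. Hence $3m\le\beta_Y\theta$.

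Apply the induction hypothesis to $X$ and $\theta_0$. If $|C\cap X|\le m$, we are done. Otherwise $|N(X)\setminus(B\cup C)|\le m$. We claim that $C$ is then $(m,\alpha)$-tame for the descendants at lag $\Delta$.

Sum \eqref{eq:noise} over the parents of these descendants. The parents lie at no more than $\log_2\Delta$ different depths, parents at the same depth are disjoint, and each has $Q\le\Delta$. So the noise sets have total weight at most $3\beta\Delta^{1/10}\log_2\Delta$. At a descendant of lag $\Delta$, each vertex of $X\cup B$ has weight at least $\theta_0\Delta^{-\sigma}$. Therefore
\[
\sum_j|R_j|/m=O(\Delta^{1/10+5\sigma}\log\Delta)\le\alpha,
\]
which proves the claim.

Since $Y$ is not flagged, either $|C\cap Y|\le2m$ or $|(N(Y)\cap B)\setminus C|\le2m$. In the second case, at most $3m$ vertices of $N(Y)\setminus C$ lie in $N(X)\cup H$.
\end{proof}

We can now show that the precision $t$ has its intended meaning.

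\begin{lemma}\label{lem:types}
At every node on the path, with $d=tL^{-\eps/10}$, every minimum cut $C$ has one of the following types:
\begin{enumerate}
\item[I.] $|C\cap X|\le t$.
\item[II.] $|C\cap X|\le2t$, and two disjoint label sets have deficiency at most $t/20$ in $X$.
\item[III.] Two distinct labels have deficiency at most $d$ in $X$.
\end{enumerate}
After a collapse, every minimum cut has type I.
\end{lemma}

\begin{proof}
At the root every minimum cut has type I. The statement about collapses follows from Lemma~\ref{lem:old}. Consider any other step, from $X$ to $X'$, with $B,m,\alpha$ as in Figure~\ref{fig:step}. Since $L\le M^{\eps/2}$, we have $m\le tM^{-\eps/2}\le t/L$. Since $t'\ge tM^{-\eta}$ and $L'\le M^3$, we have
\[
2m\le tM^{-\eta-0.3\eps}\le d'\le t' .
\]

Apply \eqref{eq:old} to $X$ with $\theta=M^{-\eps}$. If $|C\cap X|\le m$, then $C$ has type I at $X'$. Otherwise $|N(X)\setminus(B\cup C)|\le m$. Every vertex of $X\cup B$ has $w'$-weight at least $M^{-\eps}Q^{-\sigma}$. So \eqref{eq:noise} and $|C\cap X|\le3\beta$ give
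\[
\sum_j|R_j|/m\le3Q^{0.11}M^{2\eps}\le\alpha/2 .
\]
Thus $C$ is tame, and Lemma~\ref{lem:local} applies to the unmarked set $X'$.

\medskip\noindent\emph{Cases A and D.}
Here $t'=t/2$. Part (b) of Lemma~\ref{lem:local} takes type I to type II. Parts (c) and (d) take types II and III to type I or III.

\medskip\noindent\emph{Case C.}
If $C$ has type I or II, the plurality labels agree, and part (a) gives type I. If $C$ has type III, part (d) gives type I or III. Here we use that the step ends in the first round, so that $t'=tL^{-\eps/20}\ge2d+2m$.

\medskip\noindent\emph{Case B.}
The set decomposed in the last round has expansion $tM^{0.45}$, and $|C\cap X|\le3tL$. So one label $K$ contains all but a $3LM^{-0.45}$ fraction of its measure. At most $12qLM^{-0.45}$ pieces have a different plurality label. This is at most $\alpha/2$, since $Q=\Omega(q^{1-2\delta})$ and $q^{2\delta}\le M^\zeta$. So $C$ is tame with all labels $K_j$ equal to $K$, and part (a) gives type I.
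\end{proof}

\begin{theorem}\label{thm:iness}
There is a constant $c_0$ such that, whenever $n\ge k^{c_0}$, an inessential non-terminal vertex can be found in deterministic polynomial time.
\end{theorem}

\begin{proof}
Build the tree. If the construction halts, we have a piece of expansion $8k^4$ with respect to some nonempty set $U$. For every minimum cut, one label then contains all but at most $\alpha=\lfloor|U|/(8k^3)\rfloor$ vertices of $U$. Lemma~\ref{lem:peel}(i), with $X=V\setminus T$, marks every essential vertex of $U$ and fewer than $|U|$ vertices in all. We return an unmarked vertex.

Otherwise, find a path as in Lemma~\ref{lem:path}, and let $X$ be its leaf. Here $t<1/2$. So cuts of types I and II avoid $X$, and a cut of type III has two labels of deficiency $0$ in $X$. If the leaf was created by a collapse, no minimum cut meets $X$, and we return any vertex of $X$.

In the remaining case, Lemma~\ref{lem:size} gives $|U|\ge n/k^{O(1)}$ and $\beta\le k^{O(1)}$. It also shows that all weights are at least $k^{-O(1)}$, since $Q\le q$ in every step. Hence $|N(X)|\le k^{O(1)}$. Lemma~\ref{lem:peel}(ii), with $\alpha=k$, marks every essential vertex of $U$ and only $k^{O(1)}$ vertices in all. For large enough $c_0$ some vertex of $U$ is unmarked, and we return it.
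\end{proof}

\section{Mimicking Networks and Kernels}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
While $n\ge k^{c_0}$, find an inessential vertex $v$, make its neighborhood a clique, and delete it. For every query, a set avoiding $v$ is a cut in the new graph exactly when it is a cut in the old graph. Every query has a minimum cut that avoids $v$. So all minimum cut sizes are preserved, and minimum cuts of the new graph are minimum cuts of the old one. Let $Z$ be the final vertex set.
\end{proof}

For \textsc{Vertex Multiway Cut} we use the standard preprocessing based on the half-integral relaxation.

\begin{lemma}[\cite{Gui,CPPW}; see also~\cite{KW}]\label{lem:pre}
In polynomial time, an instance of \textsc{Vertex Multiway Cut} with budget $\ell$ can be either decided or replaced by an equivalent instance with budget at most $\ell$ and the following property. The terminals are pairwise non-adjacent, and their neighborhoods are nonempty, pairwise disjoint, and of total size at most $2\ell$.
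\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
Apply Lemma~\ref{lem:pre}. Remove the terminals, and let $T$ be the union of their neighborhoods. The solutions are exactly the cuts for the query that requests all pairs from different neighborhoods. Apply Theorem~\ref{thm:main}, with $k\le2\ell$, and attach the original terminals to their neighborhoods again. The resulting instance is equivalent and has $\ell^{O(1)}$ vertices.

For \textsc{Vertex Multicut} with deletable terminals, Theorem~\ref{thm:main} applies directly. If terminals may not be deleted, replace each by a clique of $\ell+1$ deletable twins, and extend the requests to all copies. A cut of size at most $\ell$ leaves a copy of each terminal, so it gains nothing by deleting copies. Apply Theorem~\ref{thm:main}, and then move the requests of each copy to a new undeletable pendant neighbor.
\end{proof}

\section{Conclusions}

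We have shown that $k^{O(1)}$ vertices suffice to cover a minimum vertex multicut for every query on $k$ terminals, and that they can be found in deterministic polynomial time. This gives a polynomial kernel for \textsc{Vertex Multiway Cut}. The main tool is a version of the heavy-coordinate theorem of~\cite{CWW} for pieces of a graph.

Our proof says little about the correct exponent, and determining it is the main question left open. It would also be useful to have a marking rule that achieves a polynomial bound without a decomposition.

\end{document}
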